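# Stationary measures for directed polymers on a strip with general weights, and differentiability of the shape function

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the phase diagram of the stationary directed polymer on a strip for arbitrary independent bulk and boundary weights whose logarithms have an exponential moment. The phases found by Bryc and Wesołowski for log-gamma weights persist without integrability. On the coexistence line the profile has a single shock, which moves as a reflected Brownian motion and is uniformly located at stationarity. The maximal current phase requires that the limit shape have no corner. We prove that the shape function of the planar directed polymer is continuously differentiable in every interior direction. The same holds for last passage percolation outside the percolation cone.

## 1. Introduction

Directed polymers in a random environment go back to Huse and Henley [HH85]. On $\mathbb Z^2$, their stationary measures are explicit only for special weights, such as those of Seppäläinen's log-gamma polymer [Sep12]. Barraquand, Corwin and Yang [BCY24] found the stationary measure of that model on a strip, and Barraquand [Bar26] expressed its Laplace transform by contour integrals.

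From these formulas, Bryc and Wesołowski [BW26] obtained the phase diagram on the strip. As for the open exclusion process [DEHP93, WWY24], there are maximal current, high density and low density phases, and a coexistence line on which the limit is uniformly distributed.

This picture is not expected to depend on solvability [Kru91, PS99]. For attractive lattice gases, the phases away from coexistence were established by Bahadoran [Bah12]. On the coexistence line, domain wall theory [KSKS98] predicts a shock that diffuses between reflecting ends.

In this paper we first prove the full phase diagram for polymers with general weights. We then justify domain wall theory for these models.

Finally, we remove the obstacle that arises in the maximal current phase. There the slope of the stationary profile is a derivative of the shape function, and the existence of this derivative for general weights is a long-standing problem. We prove that it exists in every interior direction.

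### 1.1. The polymer model on a strip

Write $[x,n]$ for the lattice point $(x+n,n)$, and call $x$ its *column* and $n$ its *row*. The strip is
$$\mathbb S_N=\{[x,n]:0\le x\le N,\ n\ge 0\}.$$
Columns $0$ and $N$ are the left and right boundaries. The other columns form the bulk.

The vertices carry independent weights $W_p=e^{\omega_p}$, with one law for the bulk and one for each boundary. Throughout the paper we assume:

**(A)** The three laws satisfy $\mathbb E e^{s_0|\omega|}<\infty$ for some $s_0>0$, and the bulk law is not a point mass.

For an up-right path $\pi$, let $\omega(\pi)$ be the sum of $\omega_p$ over all its vertices except the first. Put $Z(p,q)=\sum_{\pi:p\to q}e^{\omega(\pi)}$. It will be clear from the context whether the paths lie in the strip, in a half-space, or in the plane with bulk weights everywhere.

Given $h:\{0,\dots,N\}\to\mathbb R$ with $h(0)=0$, set $Z_0(x)=e^{h(x)}$ and
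$$Z_n(x)=W_{[x,n]}\big(Z_n(x-1)+Z_{n-1}(x+1)\big),\qquad n\ge1,$$
where terms outside the strip are zero. Equivalently,
$$Z_n(x)=\sum_{i=1}^N e^{h(i)}M_n(i,x),\qquad M_n(i,x)=W_{[i-1,1]}\,Z([i-1,1],[x,n]).\tag{1.1}$$
The vectors $H_n(x)=\log Z_n(x)-\log Z_n(0)$ form a Markov chain.

**Definition 1.1.** A *stationary measure* on the strip is an invariant probability law of $(H_n)$.

There is exactly one stationary measure, denoted by $\nu_N$. Indeed, all entries of $M_N$ are positive. By Birkhoff's theorem [Bir57], each block of $N$ rows has an image of finite diameter in Hilbert's projective metric and contracts this metric strictly. The blocks are i.i.d., so the backward iterates converge almost surely to a limit that does not depend on $h$.

The *shape function* of the polymer in the plane is
$$g(z)=\lim_{k\to\infty}\tfrac1k\,\mathbb E\log Z(0,\lfloor kz\rfloor),\qquad z\in[0,\infty)^2 .$$
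It is finite, concave, symmetric and homogeneous of degree one. Put $f_0=g(1,1)$.

Let $f_L=\lim_n\frac1n\mathbb E\log Z([0,0],[0,n])$ for the half-space polymer that has only the left boundary, and define $f_R$ in the same way. The limits exist by superadditivity. Paths that run parallel to the boundary at a large distance show that $f_L,f_R\ge f_0$.

Let $f=\max\{f_L,f_R\}$. When $f>f_0$, define
$$\rho_-=\sup_{t>0}\{g(1+t,t)-tf\},\qquad \rho_+=f-\rho_-,\qquad \kappa=\rho_+-\rho_- .\tag{1.2}$$
Concavity and symmetry give $\rho_-\le f_0/2$, so $\kappa>0$. For $s,y\in[0,1]$, let
$$\Phi_s(y)=\rho_-\min\{y,s\}+\rho_+(y-s)_+$$
be the profile with a shock at $s$.

**Theorem 1.1.** *Let $H$ have law $\nu_N$. As $N\to\infty$, the function $y\mapsto \frac1N H(\lfloor yN\rfloor)$ converges in distribution, in the uniform norm on $[0,1]$, to the following limit.*

1. *If $f_L=f_R=f_0$ (maximal current), the limit is $yf_0/2$.*
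2. *If $f_R>f_L$ (high density), the limit is $y\rho_+$.*
3. *If $f_L>f_R$ (low density), the limit is $y\rho_-$.*
4. *If $f_L=f_R>f_0$ (coexistence line), the limit is $\Phi_U(y)$ with $U$ uniform on $[0,1]$. In particular, $H(N)/N$ is asymptotically uniform on $[\rho_-,\rho_+]$.*

All four cases occur for every bulk law. We have $f_L=f_0$ when the bulk law stochastically dominates the left boundary law. Adding a constant to the left boundary variables changes $f_L$ continuously and can make it arbitrarily large. In case (4) the two boundary laws may differ.

For log-gamma weights with parameters $\alpha,u,v$, one has [Sep12]
$$g(a,b)=\min_{|z|<\alpha}\{-a\psi(\alpha+z)-b\psi(\alpha-z)\},$$
where $\psi$ is the digamma function. Also $f_L=-\psi(\alpha+w)-\psi(\alpha-w)$ with $w=\min\{u,0\}$; see [BWa23]. Theorem 1.1 at $y=1$ then gives [BW26, Theorem 1.1].

Our second result explains the uniform law. For an initial condition $h$, put
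$$a(h)=\max_{1\le i\le N}\{h(i)-i\rho_+\},\qquad b(h)=\max_{1\le i\le N}\{h(i)-i\rho_-\},\qquad \mathsf s(h)=1-\frac{b(h)-a(h)}{\kappa N}.$$
Note that $\mathsf s(h)\in[0,1]$.

**Theorem 1.2.** *Suppose $f_L=f_R>f_0$. There are constants $\sigma_L,\sigma_R\in(0,\infty)$ with the following property. If $H_0=h_N$ and $\mathsf s(h_N)\to s$, then*
$$\tfrac1N H_{\lfloor tN^2\rfloor}(\lfloor yN\rfloor)\Rightarrow \Phi_{S_t}(y)$$
*uniformly for $(t,y)$ in compact subsets of $(0,\infty)\times[0,1]$. Here $S$ is reflected Brownian motion on $[0,1]$, started at $s$, with variance $(\sigma_L^2+\sigma_R^2)/\kappa^2$ per unit time.*

The picture of two boundaries that collect independent Brownian rewards appears in the work of Elboim and Schmid [ES22] on open TASEP. Localization at an attractive log-gamma boundary was proved by Das and Zhu [DZ24].

### 1.2. Differentiability of the shape function

Our third result concerns the plane with i.i.d. weights satisfying (A). Last passage percolation is the model in which $\log Z(p,q)$ is replaced by $\max_\pi\omega(\pi)$.

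**Theorem 1.3.**

1. *The shape function of the directed polymer is continuously differentiable on $(0,\infty)^2$.*
2. *The shape function of last passage percolation is differentiable at every point $(\xi,1-\xi)$, $0<\xi<1$, at which $g(\xi,1-\xi)<\operatorname{ess\,sup}\omega$.*

The condition in (2) holds in every direction if $\omega$ is unbounded above. By path counting, it also holds if $\omega$ has no atom at its supremum. The excluded directions form the percolation cone, whose edges were studied by Auffinger and Damron [AD13].

Differentiability is a standard unproved hypothesis in this subject; see [ADH17] for its history. It is assumed, for example, in the theorems on Busemann limits in [GRS17] and [JR20]. Bakhtin and Dow [BD23] proved it for polymers in continuous space by using shear transformations, which the lattice lacks. A recent preprint [OAI26] announces it for undirected first passage percolation with Gamma weights. We know that work only from its abstract and do not use it. To our knowledge, Theorem 1.3 is new for directed lattice models with general weights.

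The proof also uses strips. Let $\delta(r)$ be the free energy lost per step by confinement to a corridor of width $r$, and suppose that $g$ has a corner in the direction of the corridor. Relative to either extreme tangent, sideways motion in one direction is almost free. This forces the line-to-line free energy of a corridor to have small upward fluctuations. Relative to the middle tangent, sideways motion has a linear cost in both directions, and such small fluctuations cannot pay for it. Widening the corridor therefore gains almost nothing, and $\delta$ decays more slowly than every power. This contradicts an elementary polynomial upper bound.

We do not address strict concavity, fluctuation exponents, or the half-space limit of $\nu_N$ for general weights.

### 1.3. Overview of the paper

Section 2 collects general estimates for free energies. Section 3 proves Theorem 1.3. Section 4 proves parts (1)–(3) of Theorem 1.1. Section 5 treats the coexistence line. The appendix contains the proofs of two estimates from Section 2.

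## 2. Estimates for free energies

The *level* of $p\in\mathbb Z^2$ is $p_1+p_2$. For $z\in[0,\infty)^2$ we write $|z|=z_1+z_2$. Constants $c,C$ are positive and may change from line to line.

We use the standard shape theorem [Mar04, RS14] in the form
$$\mathbb E\log Z(0,q)\le g(q),\qquad \mathbb E\log Z(0,q)=g(q)+o(|q|).\tag{2.1}$$
The second relation is uniform as $|q|\to\infty$ with $q/|q|$ in a compact subset of the open quadrant.

Consider a variable of the form
$$X=\log\sum_{\pi\in\Pi}e^{c(\pi)+\omega(\pi)},\tag{2.2}$$
where $\Pi$ is a finite nonempty family of paths and the numbers $c(\pi)$ are deterministic. The next two lemmas are proved in Appendix A.

**Lemma 2.1.** *Suppose that $X$ involves the weights of at most $m$ levels and at most $V\ge3$ vertices. Then, for $|s|\le s_0/2$,*
$$\mathbb E e^{s(X-\mathbb EX)}\le C\exp(s^2m\log^4V).$$
*Consequently $\mathbb P(|X-\mathbb EX|>\lambda\sqrt m\log^2V)\le Ce^{-c\lambda}$ for $\lambda>0$. The same holds for $X=\max_\pi\{c(\pi)+\omega(\pi)\}$.*

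The following bound is in the spirit of [WA90, NP95].

**Lemma 2.2.** *Let $Q(p)$ be the probability that $\omega_p$ occurs in $\omega(\pi)$, when $\pi$ is chosen with probability proportional to its term in (2.2). For every finite nonempty set $A$ of bulk vertices,*
$$\operatorname{Var}X\ge \frac{c}{|A|}\Big(\sum_{p\in A}\mathbb EQ(p)\Big)^2 .$$

Stopping times will refer to the filtration $(\mathcal F_t)$ generated by the weights on levels up to $t$.

**Lemma 2.3.** *Let $\Lambda$ be a linear function with $g\le\Lambda$. Let $\tau\ge1$ be a bounded stopping time and let $q\in\mathbb Z_{\ge0}^2$ be an $\mathcal F_\tau$-measurable point on level $\tau$. Suppose that both depend only on weights on positive levels. Then*
$$\mathbb E[\log Z(0,q)-\Lambda(q)]\le0 .$$

*Proof.* Repeat the rule that selects $q$, starting each time from the last selected point. This gives points $q_1,q_2,\dots$ such that the variables $\log Z(q_{i-1},q_i)-\Lambda(q_i-q_{i-1})$ are i.i.d. and integrable. By superadditivity and (2.1), the sum of the first $k$ of them is at most
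$$\max_{|z|\le Ck}\{\log Z(0,z)-\mathbb E\log Z(0,z)\}.$$
By Lemma 2.1 this is $o(k)$ in probability. The law of large numbers completes the proof. ∎

## 3. Proof of Theorem 1.3

We write the proof for the polymer. The one change needed for last passage percolation is given in Section 3.4.

Put $\gamma(\xi)=g(\xi,1-\xi)$. By concavity and homogeneity, it suffices to show that $\gamma$ is differentiable on $(0,1)$. Suppose, to the contrary, that for some $\xi\in(0,1)$
$$2\beta:=\gamma'(\xi-)-\gamma'(\xi+)>0 .$$
Define the linear functions
$$y(z)=z_1-\xi(z_1+z_2),\qquad \Lambda_\pm(z)=\gamma(\xi)(z_1+z_2)+\gamma'(\xi\pm)\,y(z),\qquad \Lambda_0=\tfrac12(\Lambda_++\Lambda_-).$$
Then $\Lambda_\pm=\Lambda_0\mp\beta y$, and
$$g\le\Lambda_0-\beta|y|,\qquad g(z)=\Lambda_0(z)-\beta|y(z)|+o(|y(z)|)\quad\text{as } y(z)/|z|\to0 .\tag{3.1}$$

### 3.1. Free energy of a corridor

For a closed interval $I$ of length $|I|\ge1$, the *corridor* $I$ is the set $\{p:y(p)\in I\}$. A step changes $y$ by $1-\xi$ or by $-\xi$, so every path in a corridor can be continued inside it. Lattice translations map corridors to corridors of the same width. Translation by $(1,-1)$ preserves levels and shifts $I$ by one.

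For levels $s\le t$ and $e\in\{-,0,+\}$, define
$$F^e_I(s,t)=\log\sum_\pi\exp\{\omega(\pi)-\Lambda_e(\Delta\pi)\}.$$
The sum is over all paths in the corridor from level $s$ to level $t$, and $\Delta\pi$ is the displacement of $\pi$. These quantities increase with $I$. Splitting paths at a level and using the Cauchy–Schwarz inequality give
$$F^e_I(s,u)\le F^e_I(s,t)+F^e_I(t,u),\qquad F^0_I\le\tfrac12(F^+_I+F^-_I).\tag{3.2}$$

For each $r$, the sequence $\sup_{|J|=r}\mathbb EF^e_J(0,m)$ is subadditive in $m$. Define
$$\delta(r)=-\lim_{m\to\infty}\frac1m\sup_{|J|=r}\mathbb EF^e_J(0,m).$$
The limit does not depend on $e$, since $|F_J^\pm-F_J^0|\le\beta r$. The function $\delta$ is nonincreasing.

An interval of length $r+1$ contains an integer translate of every interval of length $r$. Fekete's lemma therefore gives
$$\mathbb EF_I^e(0,m)\ge-m\delta(r)\qquad\text{for all } m \text{ and all } I \text{ with } |I|=r+1.\tag{3.3}$$

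The key estimate is an upper bound that is uniform in the length of the corridor.

**Lemma 3.1.** *For every $\varepsilon>0$ there is $r_0$ such that*
$$\mathbb EF_I^\pm(0,\tau)\le\varepsilon|I|$$
*whenever $|I|\ge r_0$ and $\tau\ge 0$ is a bounded stopping time depending only on weights on positive levels.*

*Proof.* We treat $F^+$; the other case is symmetric. Put $r=|I|$. By (3.1), there is $\eta>0$ such that the sector $0\le y(z)\le2\eta|z|$ lies in the open quadrant and
$$g(z)\ge\Lambda_+(z)-\tfrac\varepsilon4\,y(z)$$
in that sector. Let $o$ be the lattice point on level $-\lceil r/\eta\rceil$ with $y(o)\in(\min I-1,\min I]$.

For each vertex $p$ of the corridor on level $0$, the vector $p-o$ lies in the sector and $y(p-o)\le r+1$. Hence (2.1) and Lemma 2.1 give
$$\mathbb E\min_p\{\log Z(o,p)-\Lambda_+(p-o)\}\ge-\tfrac\varepsilon4(r+1)-o(r).$$

Now let $(p,q)$ be the pair of endpoints that contributes most to $F_I^+(0,\tau)$. There are at most $(r+1)^2$ pairs, so
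$$\log Z(o,q)-\Lambda_+(q-o)\ge\log Z(o,p)-\Lambda_+(p-o)+F_I^+(0,\tau)-2\log(r+1).$$
The left side has nonpositive expectation by Lemma 2.3, applied with origin $o$. Taking expectations proves the claim for large $r$. ∎

Together with (3.3), the lemma shows that $\delta(r)\ge0$ for large $r$. From now on, widths denoted by $r$ are integers.

**Lemma 3.2.** *Let $|I|=r+1$. As $r\to\infty$, uniformly in $I$, $m$ and $a>0$,*
$$\mathbb E|F_I^\pm(0,m)|\le3m\delta(r)+o(r),\tag{3.4}$$
$$\mathbb P\Big(\max_{t\le m}F_I^\pm(0,t)\ge a\Big)\le\frac{3m\delta(r)+o(r)}{a}.\tag{3.5}$$

*Proof.* Fix a sign. Let $F$ and $F'$ be the free energies from level $0$ to level $m$ of the corridors $I$ and $I+r+2$. They are independent and identically distributed. Both are bounded by the free energy of a single corridor of width $2r+3$, so Lemma 3.1 gives $\mathbb E\max\{F,F'\}\le o(r)$. By (3.3),
$$\mathbb E|F-\mathbb EF|\le\mathbb E|F-F'|=2\big(\mathbb E\max\{F,F'\}-\mathbb EF\big)\le2m\delta(r)+o(r).$$
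Since $|\mathbb EF|\le m\delta(r)+o(r)$, we obtain (3.4).

Let $\tau$ be the first $t\le m$ with $F_I^\pm(0,t)\ge a$, and put $\tau=m$ if there is none. Then $a$ times the probability in (3.5) is at most
$$\mathbb EF_I^\pm(0,\tau)+\mathbb E|F_I^\pm(0,m)|.$$
Now apply Lemma 3.1 and (3.4). ∎

### 3.2. The cost of confinement

**Lemma 3.3.** *For all large $r$, we have $r^{-5}\le\delta(r)\le Cr^{-2/5}$.*

*Proof.* For the lower bound, take $|I|=r+1$, $m=r^6$ and $X=F_I^+(0,m)$. Every path uses $m$ weights out of at most $m(r+2)$. Lemma 2.2 gives
$$\operatorname{Var}X\ge cm/r.\tag{3.6}$$
Lemma 2.1 gives $\|X-\mathbb EX\|_4\le C\sqrt m\log^2r$. By Hölder's inequality,
$$\mathbb E|X-\mathbb EX|\ge\frac{(\operatorname{Var}X)^{3/2}}{\|X-\mathbb EX\|_4^2}\ge\frac{c\,r^{3/2}}{\log^4r}.$$
Comparison with (3.4) yields $\delta(r)\ge r^{-5}$.

For the upper bound we use fractional moments; compare [CV06, AZ13]. Write $T(p,q)=\log Z(p,q)-\Lambda_0(q-p)$. Let $m$ be large and put $s=m^{-1/2}$. Split paths at levels $m,2m,\dots$ and use the subadditivity of $x\mapsto x^s$ to get
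$$\mathbb E\Big(\sum_{|q|=km}e^{T(0,q)}\Big)^s\le\Big(\sum_{|q|=m}\mathbb Ee^{sT(0,q)}\Big)^k .$$
By Jensen's inequality and (2.1), the left side is at least $e^{-o(k)}$ as $k\to\infty$. The sum on the right is therefore at least one.

Lemma 2.1 now provides a point $q$ on level $m$ with
$$\mathbb ET(0,q)\ge-C\sqrt m\log^4m .$$
Since $\mathbb ET(0,q)\le-\beta|y(q)|$, we also have $|y(q)|\le m^{3/5}$.

Make the displacement $q$, return to $|y|\le1$ along a fixed path with $O(m^{3/5})$ steps, and repeat. All these paths stay in $|y|\le m+1$. Each round takes at least $m$ levels and has expected value at least $-Cm^{3/5}$. Hence $\delta(2m+2)\le Cm^{-2/5}$, and monotonicity completes the proof. ∎

The next lemma shows that the loss measured by $\delta$ occurs with substantial probability.

**Lemma 3.4.** *There is $C_0$ such that, for all large $r$, every interval $J$ of length $r$, and $n=\lceil C_0r/\delta(2r)\rceil$,*
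$$\mathbb P\Big(\min_{t\le n}F_J^0(0,t)\le-r\Big)\ge\tfrac12 .$$

*Proof.* Let $\tau$ be the first $t\le n$ with $F_J^0(0,t)\le-r$, and put $\tau=n$ if there is none.

In one step, $F_J^0(0,t)$ decreases by at most $C+\max|\omega_p|$, where the maximum is over the corridor up to level $n$. By Lemma 3.3, $n\le r^7$ for large $r$, so this maximum has expectation $O(\log r)$. Consequently the best pair of endpoints in $F_J^0(0,\tau)$ has expected value at least $-2r$.

We repeat this construction. Suppose that a round starts on level $t$. Translate $J$ by the lattice vector on level $t$ whose $y$-coordinate belongs to $[0,1)$. Run the stopping rule in the translated corridor, and select its best pair of endpoints. Then skip $k=\lceil C_1r\rceil$ levels and begin the next round. The durations and values of the rounds are i.i.d.

Take $C_1$ large, depending only on $\xi$. The end of each round can then be joined to the start of the next by a lattice path that follows the straight segment between them. These connecting paths are chosen without looking at the skipped levels, so their average value is at least $-Cr$. All paths lie in one corridor $J'$ of width $2r$.

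By the law of large numbers and Lemma 2.1,
$$\limsup_{t\to\infty}\tfrac1t\,\mathbb EF^0_{J'}(0,t)\ge-\frac{Cr}{\mathbb E\tau},$$
where $C$ does not depend on $C_0$. Thus $\mathbb E\tau\le Cr/\delta(2r)$. Markov's inequality gives $\mathbb P(\tau=n)\le C/C_0$, and we take $C_0=2C$. ∎

### 3.3. Conclusion of the proof of Theorem 1.3(1)

Fix an integer $K\ge2$. We show that
$$\delta(2r)\le C_2\log K\cdot\delta(Kr)\qquad\text{for all } r\ge r_0(K),\tag{3.7}$$
with $C_2$ independent of $K$. Set
$$I=[0,Kr+1],\qquad a=\frac{\min\{\beta,1\}}{20}\,r,\qquad m=\Big\lfloor\frac{a}{100\,\delta(Kr)}\Big\rfloor .$$
Lemma 3.3 shows that $m\le(Kr)^6$. As $K$ is fixed, the right side of (3.4), with $Kr$ in place of $r$, is at most $a/25$ for large $r$.

Let $\mathcal E$ be the event on which, for both signs,
$$\max_{t\le m}F_I^\pm(0,t)\le a,\qquad\max_{t\le m}F_I^\pm(t,m)\le2a,\qquad F_I^0(0,m)\ge-a.\tag{3.8}$$
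We estimate the probability that each condition fails.

* By (3.5), the first fails with probability at most $2/25$.
* For the second, rotate the lattice by $180^\circ$ and reverse the paths. This preserves displacements and changes only which endpoint weight is omitted. That change is at most $2\log^2r$ with probability tending to one. Thus (3.5) bounds the failure probability by $2/25+o(1)$.
* For the third, (3.2)–(3.4) give
$$\mathbb E(F_I^0)_-=\mathbb E(F^0_I)_+-\mathbb EF^0_I\le \tfrac a{25}+\tfrac a{100},$$
so it fails with probability at most $1/20$.

Hence $\mathbb P(\mathcal E)\ge1/2$. By (3.2), the two upper bounds in (3.8) also hold for $F_I^0$ on this event.

We now use the corner. Consider the paths counted in $F_I^0(0,m)$ whose $y$-coordinate at some level $t$ differs from its initial value by at least $r/4$. Use $\Lambda_0=\Lambda_\pm\pm\beta y$ for the portion before level $t$. On $\mathcal E$, their total contribution to $\exp F_I^0(0,m)$ is at most
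$$\sum_{t\le m}\big(e^{F_I^+(0,t)}+e^{F_I^-(0,t)}\big)\,e^{-\beta r/4}\,e^{F_I^0(t,m)}\le 2(m+1)e^{3a-\beta r/4}\le\tfrac12e^{-a}.$$

Every remaining path lies in one of at most $3K$ fixed corridors $J\subset I$ of width $r$. So on $\mathcal E$, one of these corridors satisfies
$$F_J^0(0,m)\ge-a-\log(6K)\ge-2a .$$
For that corridor and all $0\le s\le t\le m$, relations (3.2) and (3.8) yield
$$F_J^0(s,t)\ge F_J^0(0,m)-F_I^0(0,s)-F_I^0(t,m)\ge-5a>-r.\tag{3.9}$$

Let $n$ be as in Lemma 3.4, and apply that lemma on $\lfloor m/n\rfloor$ disjoint ranges of levels. By independence, a given $J$ satisfies (3.9) with probability at most $2^{-\lfloor m/n\rfloor}$. Therefore
$$\tfrac12\le3K\,2^{-\lfloor m/n\rfloor},$$
and so $m\le n\log_2(12K)$. Substituting the definitions of $m$ and $n$ proves (3.7).

Choose an integer $M$ so large that $C_2\log(2M)\le M^{1/3}$. With $K=2M$, iteration of (3.7) gives
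$$\delta(M^i\cdot2r)\ge M^{-i/3}\delta(2r)>0,\qquad i\ge1,$$
for a fixed large $r$. This contradicts the upper bound in Lemma 3.3. ∎

### 3.4. Proof of Theorem 1.3(2)

Replace logarithms of sums over paths by maxima. Every step above remains valid except the use of Lemma 2.2 to obtain (3.6). We prove (3.6) directly.

Let $\pi^*$ be a maximizing path for $X=F_I^+(0,m)$, where $m=r^6$. Let $X'$ result from replacing $\omega_p$ by an independent copy $\omega_p'$. The variable $X$ is increasing in $\omega_p$. If $\pi^*$ uses this weight, then $X'-X\ge\omega'_p-\omega_p$. Consequently,
$$\operatorname{Cov}(X,\omega_p)=\tfrac12\mathbb E(X-X')(\omega_p-\omega_p')\ge\tfrac12\mathbb E\big[\phi(\omega_p);\ \pi^*\text{ uses }\omega_p\big],$$
where $\phi(x)=\mathbb E(\omega-x)_+^2$ is convex and nonincreasing.

Lemma 3.1 gives $\mathbb E\,\omega(\pi^*)\le m\gamma(\xi)+Cr$. Summing over the corridor and using Jensen's inequality, we get
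$$\operatorname{Cov}\Big(X,\sum_p\omega_p\Big)\ge\tfrac m2\,\phi\big(\gamma(\xi)+Cr/m\big)\ge cm,$$
because $\gamma(\xi)<\operatorname{ess\,sup}\omega$. The Cauchy–Schwarz inequality now gives (3.6). ∎

## 4. Proof of Theorem 1.1 off the coexistence line

### 4.1. Decomposition of paths

Define the linear functions
$$G_0([x,n])=nf_0+xf_0/2,\qquad G([x,n])=nf+x\rho_-,$$
the second one when $f>f_0$. Concavity, symmetry and (1.2) give
$$g\le G_0,\qquad g([x,n])\le G([x,n])-\kappa x_-,\tag{4.1}$$
where $x_-=\max\{-x,0\}$.

Let $Z^\circ(p,q)$ be the sum over paths whose vertices other than $p$ and $q$ lie in the bulk. Let $Z^L(k,l)$ be the sum over paths from $[0,k]$ to $[0,l]$ that avoid the right boundary. Define $Z^R(k,l)$ similarly. The reflection $(j,n)\mapsto(n+N,j)$ exchanges the two boundaries, so estimates for $Z^L$ also apply to $Z^R$.

An event holds *with overwhelming probability* if its complement has probability $O(N^{-k})$ for every $k$.

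**Lemma 4.1.** *Fix $\varepsilon,t_0,T>0$. With overwhelming probability, the following bounds hold simultaneously in rows $0,\dots,N^3$.*

(a) *$|\omega_p|\le\log^2N$.*

(b) *$\log Z^\circ(p,q)\le g(q-p)+|q-p|^{1/2}\log^5N$.*

(c) *$\log Z^L(k,l)\le(l-k)f_L+(l-k)^{1/2}\log^5N$.*

(d) *$\log Z^\circ(p,q)\ge g(q-p)-\varepsilon N$, provided that $|q-p|\le TN$ and both coordinates of $q-p$ are at least $t_0|q-p|$.*

(e) *$\log Z^L(k,l)\ge(l-k)f_L-\varepsilon N$, provided that $l-k\le TN$.*

*Proof.* Part (a) follows from (A). For (b) and (c), superadditivity bounds the expectations, apart from a possible boundary weight at $q$. Lemma 2.1 and a union bound then apply.

For (d), fix a small $\theta>0$. If $|q-p|\le\sqrt\theta N$, use a single path. Otherwise, use fixed paths with $O(\theta N)$ steps to move both endpoints to distance at least $\theta N$ from the boundaries. This changes the free energy and $g$ by $O(\theta N)$. Divide the remaining segment into pieces of length between $\theta N/4$ and $\theta N/2$. All paths across each piece lie in the bulk. Apply (2.1) and Lemma 2.1 to the pieces, and choose $\theta$ small in terms of $\varepsilon$.

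For (e), force the path to return to the boundary after every $B$ rows. Choose $B$ fixed and so large that the expected free energy per row is at least $f_L-\varepsilon/(2T)$. These paths avoid the right boundary when $N>B$, and Lemma 2.1 applies. ∎

Suppose $f>f_0$. Choose $t>0$ that attains the supremum in (1.2) to within $\varepsilon$. Apply (d) to the displacement $[x,\lceil tx\rceil]$ when $x\ge0$, and to $[x,|x|+\lceil t|x|\rceil]$ when $x<0$. We find that, with overwhelming probability, any two columns can be joined in at most $(t+2)N$ rows with
$$\log Z^\circ(p,q)\ge G(q-p)-\kappa x_--3\varepsilon N.\tag{4.2}$$
Here $x$ is the change of column, and the starting row is arbitrary.

A *sojourn* of a path is a maximal portion that begins and ends on one boundary and avoids the other. Removing the sojourns leaves *bulk segments*: an initial segment, a final segment, and *crossings* from one boundary to the other.

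In rows up to $N^3$, there are at most $N^{C(j+1)}$ choices of cut points for a path with $j$ crossings. For each choice, the total weight is bounded by the product of the corresponding factors $Z^\circ$, $Z^L$ and $Z^R$. A crossing from right to left takes at least $N$ rows. Thus a path spanning $TN$ rows has at most $2T+1$ crossings.

In lower bounds for $M_n(i,\cdot)$ we start at $[i-1,1]$. By Lemma 4.1(a), this costs only $O(\log^2N)$.

### 4.2. Proof of Theorem 1.1(1)

Let $n=TN$ with $T$ a large fixed integer. Since $f_L=f_R=f_0$, Lemma 4.1 and (4.1) bound the free energy of every piece by $G_0$ of its displacement plus $N^{2/3}$. Therefore
$$\log M_n(i,x)\le nf_0+(x-i)f_0/2+o(N).$$

By Theorem 1.3 and symmetry, $\nabla g(1,1)=(f_0/2,f_0/2)$. Hence, given $\varepsilon>0$, we can choose $T$ so that
$$g([x-i,n])\ge G_0([x-i,n])-\varepsilon N\qquad\text{whenever } |x-i|\le N.$$
Lemma 4.1(d) now gives, uniformly in $i$ and $x$,
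$$\big|\log M_n(i,x)-nf_0-(x-i)f_0/2\big|\le3\varepsilon N .$$
By (1.1), $|H_n(x)-xf_0/2|\le6\varepsilon N$ for every initial condition, with overwhelming probability. Starting from $\nu_N$ proves the claim. ∎

### 4.3. Proof of Theorem 1.1(2) and (3)

Suppose that $f=f_L>f_R$, and again take $n=TN$. Every piece with column displacement $x'$ has free energy at most $G$ of its displacement, minus $\kappa x'_-$, plus $N^{2/3}$.

A path from $[i,0]$ that visits the left boundary moves left by at least $i$ columns before that visit. The free energy of all such paths to $[x,n]$ is therefore at most
$$G([x-i,n])-\kappa i+o(N)=nf+x\rho_--i\rho_++o(N).\tag{4.3}$$
Paths that avoid the left boundary have free energy at most $nf_R+CN$, with $C$ independent of $T$. For large $T$ they are negligible compared with (4.3).

Conversely, go to the left boundary by (4.2), stay there using Lemma 4.1(e), and leave for column $x$ by (4.2). For large $T$, this attains (4.3) to within $8\varepsilon N$. Formula (1.1) then gives $H_n(x)=x\rho_-+O(\varepsilon N)$, uniformly in $x$ and in the initial condition. This proves (3).

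If $f=f_R>f_L$, use the right boundary instead. A path moves left by at least $N-x$ columns after its last visit there. The same two bounds give
$$\log M_n(i,x)=nf+(N-i)\rho_--(N-x)\rho_++O(\varepsilon N),$$
which proves (2). ∎

## 5. The coexistence line

### 5.1. Free energy along an attractive boundary

Consider the left half-space polymer with $f_L>f_0$, and put $L(k,l)=\log Z([0,k],[0,l])$.

**Lemma 5.1.** *With overwhelming probability as $m\to\infty$, for all $0\le k\le j\le l\le m$,*
$$0\le L(k,l)-L(k,j)-L(j,l)\le m^{1/40}.\tag{5.1}$$
*Moreover, at least half of $e^{L(k,l)}$ comes from paths that stay within $m^{1/50}$ columns of the boundary.*

*Proof.* Put $u=m^{1/50}$ and $\eta=(f_L-f_0)/3$. By Lemma 2.1, with overwhelming probability,
$$L(a,b)\ge(b-a)(f_L-\eta),\qquad\log Z^\circ([0,a],[0,b])\le(b-a)(f_0+\eta)$$
whenever $0\le a<b\le m$ and $b-a\ge u$.

The paths from $[0,k]$ to $[0,l]$ with consecutive boundary visits in such rows $a,b$ have total weight
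$$e^{L(k,a)}\,Z^\circ([0,a],[0,b])\,e^{L(b,l)}\le e^{L(k,l)-\eta u},$$
by superadditivity. Summing over $a,b$ shows that paths whose gaps between visits are all shorter than $u$ carry at least half of the weight. These paths stay within $u$ columns of the boundary.

Each of them visits the boundary in some rows $a\in[j-u,j]$ and $b\in[j,j+u]$ with $k\le a$ and $b\le l$. Hence
$$L(k,l)\le\log\big(2(u+1)^2\big)+\max_{a,b}\{L(k,a)+L(a,b)+L(b,l)\}.$$
Use $L(k,a)\le L(k,j)-L(a,j)$ and $L(b,l)\le L(j,l)-L(j,b)$. The three short terms are $O(u\log^2m)$, which proves the upper bound in (5.1). The lower bound is superadditivity. ∎

**Proposition 5.2.** *We have $|\mathbb EL(0,m)-mf_L|\le Cm^{1/40}$. There is $\sigma_L\in(0,\infty)$ such that*
$$N^{-1}\big(L(0,\lfloor tN^2\rfloor)-tN^2f_L\big)\Rightarrow\sigma_LB_t$$
*locally uniformly in $t$, where $B$ is standard Brownian motion.*

*Proof.* The middle term of (5.1) has polynomially bounded fourth moment, so its $L^2$ norm is at most $Cm^{1/40}$. In particular,
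$$0\le\mathbb EL(0,2m)-2\mathbb EL(0,m)\le Cm^{1/40}.$$
Summation over dyadic scales proves the first assertion.

Let $v(m)^2=m^{-1}\operatorname{Var}L(0,m)$. Lemma 2.1 gives $v(m)\le C\log^2m$. For $m^{1.1}\le n\le m^{1.3}$, divide $[0,n]$ into blocks of length $m$ and a remainder. The blocks are independent, so (5.1) yields
$$|v(n)-v(m)|\le C\sqrt{m/n}\,\log^2m+Cn^{1/2+1/40}/m\le Cm^{-1/25}.$$
Iterating this estimate shows that $v(m)$ has a finite limit $\sigma_L$ and that $|v(m)-\sigma_L|\le Cm^{-1/25}$.

Apply Lemma 2.2 to $L(0,m)$, with $A$ the set of vertices in rows $0,\dots,m$ and columns $1,\dots,\lfloor m^{1/50}\rfloor$. Every path uses at least $m$ bulk weights, so Lemma 5.1 gives $\sum_{p\in A}\mathbb EQ(p)\ge m/3$. Thus $v(m)\ge cm^{-1/100}$. Since $1/100<1/25$, it follows that $\sigma_L>0$.

Finally, divide $[0,TN^2]$ into blocks of length $\lfloor N^{3/2}\rfloor$. There are $O(N^{1/2})$ blocks, and the accumulated errors in (5.1) and in the means are $o(N)$. By Lemma 2.1, the centered process oscillates by $o(N)$ within each block. The same lemma bounds the sum of the fourth central moments of the blocks by $N^{7/2}\log^CN=o(N^4)$. The invariance principle for independent triangular arrays now applies. ∎

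### 5.2. Proof of Theorem 1.2

Assume $f_L=f_R=f>f_0$. Let $X_n+nf$ be the free energy from $[0,0]$ to $[0,n]$ of paths confined to columns $x\le N/3$. Define $X'_n$ in the same way at the right boundary, using columns $x\ge2N/3$.

The processes $X$ and $X'$ are independent. Apply Lemma 5.1 with $m=N^3$, together with Lemma 2.1 and Proposition 5.2. With overwhelming probability, for $0\le k\le l\le N^3$,
$$\big|\log Z^L(k,l)-(l-k)f-(X_l-X_k)\big|\le N^{1/10},\qquad |X_l-X_k|\le\sqrt{l-k}\,\log^5N+N^{1/10}.\tag{5.2}$$
The same bounds hold for $Z^R$ and $X'$. Also, $N^{-1}(X,X')_{\lfloor tN^2\rfloor}$ converges to a pair of independent Brownian motions with variances $\sigma_L^2$ and $\sigma_R^2$.

A *schedule* on $[0,n]$ consists of an initial side and switching times $0\le k_1\le\dots\le k_j\le n$. Its value is the sum of the following terms:

* $a(h)$ if it starts on the left, and $b(h)$ if it starts on the right;
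* the increments of $X$ while it is on the left, and those of $X'$ while it is on the right;
* $-\kappa N$ for each switch from right to left.

Let $a_n$ and $b_n$ be the largest values of schedules that end on the left and on the right, respectively.

**Lemma 5.3.** *Fix $T>0$. Uniformly in $h$, in $0\le x\le N$ and in $N^{3/2}\le n\le TN^2$,*
$$\log Z_n(x)=G([x,n])+\max\{a_n,\ b_n-\kappa(N-x)\}+o(N)$$
*in probability.*

We first deduce the theorem and prove the lemma afterwards. We have $a_0=a(h)$ and $b_0=b(h)$. With $\Delta X_n=X_n-X_{n-1}$, the definition gives
$$a_n=\max\{a_{n-1}+\Delta X_n,\ b_{n-1}+\Delta X'_n-\kappa N\},\qquad b_n=\max\{a_{n-1}+\Delta X_n,\ b_{n-1}+\Delta X'_n\}.$$
Put $S^N_n=1-(b_n-a_n)/(\kappa N)$. Then $S_0^N=\mathsf s(h)$, and $S_n^N$ is the point of $[0,1]$ nearest to
$$S^N_{n-1}+\frac{\Delta X_n-\Delta X'_n}{\kappa N}.$$
Thus $S^N$ is the Skorokhod reflection in $[0,1]$ of $\mathsf s(h)+(X-X')/(\kappa N)$. The reflection map is continuous in the uniform norm [KLRS07], so $S^N_{\lfloor tN^2\rfloor}\Rightarrow S_t$.

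Subtracting the case $x=0$ in Lemma 5.3 gives
$$H_n(x)=x\rho_-+\kappa\,(x-NS_n^N)_++o(N)=N\Phi_{S^N_n}(x/N)+o(N).$$
This proves Theorem 1.2. ∎

*Proof of Lemma 5.3.* We first bound the number of useful switches. By tightness, outside an event of arbitrarily small probability, $[0,TN^2]$ can be divided into a fixed number $J$ of intervals on each of which both $X$ and $X'$ oscillate by at most $\kappa N/8$.

On this event, a schedule with $j$ switches has value at most
$$b(h)+(j+J)\kappa N/8-\lfloor j/2\rfloor\kappa N .$$
On the other hand, $b_n\ge a_n\ge b(h)-\kappa N-J\kappa N/8$. It follows that
$$\text{a schedule with } j>J+6\text{ switches has value at most } a_n-j\kappa N/8.\tag{5.3}$$

*Upper bound.* For a bulk segment from row $k$ to row $l$ with column displacement $x'$, we claim that
$$\log Z^\circ\le G([x',l-k])-\kappa x'_-+\min\{X_l-X_k,\ X'_l-X'_k\}+N^{3/5}.\tag{5.4}$$
If $l-k\le C_3N$, this follows from Lemma 4.1(b), the second inequality in (4.1), and (5.2). If $l-k>C_3N$, use instead
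$$g\le G_0\le G-(f-f_0)(l-k)+CN .$$
For a large constant $C_3$, this proves (5.4) even with $\kappa N$ in place of $\kappa x'_-$.

Cut a path from $[i,0]$ to $[x,n]$ as in Section 4.1. If it visits a boundary and has $j$ crossings, it determines a schedule with $j$ switches. We bound its sojourns by (5.2) and its bulk segments by (5.4), and compare the total with $G([x,n])$.

The initial condition and the first segment contribute at most $h(i)-i\rho_+\le a(h)$ if the first sojourn is on the left. They contribute at most $h(i)-i\rho_-\le b(h)$ if it is on the right. A final segment that starts on the right costs $\kappa(N-x)$. The remaining terms are those in the value of the schedule.

The errors, including the number of choices of cut points, add at most $C(j+1)N^{3/5}$. By (5.3), summation over $j$ gives the required upper bound. Paths that visit neither boundary are covered by the stronger form of (5.4), because $b(h)-\kappa N+X_n\le a_n$.

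*Lower bound.* By (5.3), optimal schedules have at most $J+6$ switches. Fix $\varepsilon>0$ and take $t$ as in (4.2). Move the switching times by $O(N)$ so that they are at least $3(t+2)N$ apart, and at least that far from $0$ and $n$. This is possible because $n\ge N^{3/2}$. By (5.2), it changes the value by $o(N)$.

Start at a site that attains $a(h)$ or $b(h)$, according to the initial side. Use (4.2) for the initial segment, the crossings and the final segment, and use (5.2) for the sojourns. The increments of $X$ and $X'$ during the bulk segments are $o(N)$. We obtain the claimed lower bound with error at most $C(J+1)\varepsilon N+o(N)$. Since $\varepsilon$ is arbitrary, the lemma follows. ∎

### 5.3. Proof of Theorem 1.1(4)

Start the chain from $\nu_N$, independently of the weights. Every subsequence has a further subsequence along which $\mathsf s(H_0)$ converges in law.

Lemma 5.3 is uniform in the initial condition, so Theorem 1.2 applies to these random initial data. By stationarity, the rescaled profile under $\nu_N$ converges along this subsequence to $\Phi_{S_t}$, for every $t>0$. Reflected Brownian motion on $[0,1]$ with positive variance converges to the uniform law as $t\to\infty$. The subsequential limit is therefore $\Phi_U$. ∎

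## Appendix A. Concentration and variance

*Proof of Lemma 2.1.* Truncate all variables $\omega_p$ to $[-D,D]$, where $D=\log^2V$, and let $\bar X$ be the resulting value of $X$. Then
$$|X-\bar X|\le R:=\sum_p(|\omega_p|-D)_+,\qquad \mathbb Ee^{s_0R}\le(1+Ce^{-s_0D})^V\le C .$$
A path meets each level at most once, so changing the weights on one level changes $\bar X$ by at most $2D$. The bounded differences inequality gives
$$\mathbb Ee^{s(\bar X-\mathbb E\bar X)}\le e^{s^2mD^2/2}.$$
The Cauchy–Schwarz inequality now gives the exponential moment bound. The tail bound follows by taking $s=\pm c/(\sqrt m\,D)$. ∎

*Proof of Lemma 2.2.* Fix a bulk vertex $p$, and regard $X$ as a function of $\omega_p=w$. It has the form $\log(A_0+A_1e^w)$ with $A_0,A_1\ge0$. Its derivative $Q_w$ satisfies $Q_w\ge e^{-|w-\omega_p|}Q(p)$.

Let $X'$ result from replacing $\omega_p$ by an independent copy $\omega_p'$, and put $d=|\omega_p-\omega_p'|$. Integration in $w$ gives
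$$\operatorname{Cov}(X,\omega_p)=\tfrac12\mathbb E(X-X')(\omega_p-\omega'_p)\ge\tfrac12\mathbb E\big[Q(p)\,d\,(1-e^{-d})\big].$$
Since the bulk law is not a point mass,
$$\inf_{w\in\mathbb R}\mathbb E\big[|\omega-w|\,(1-e^{-|\omega-w|})\big]>0 .$$
Averaging first over $\omega'_p$ therefore yields $\operatorname{Cov}(X,\omega_p)\ge c\,\mathbb EQ(p)$. Sum over $p\in A$, and apply the Cauchy–Schwarz inequality to $\operatorname{Cov}(X,\sum_{p\in A}\omega_p)$. ∎
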